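\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\spd}{\operatorname{sp}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Constant Milnor number and Bekka's condition]
{Constant Milnor number, Bekka's condition\\ and subanalytic triviality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holomorphic one-parameter family of isolated hypersurface
singularities has constant Milnor number if and only if it is $(C)$-regular
in the sense of Bekka. In particular constant topological type implies
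$(C)$-regularity, which answers a question recorded by Pl\'enat and Trotman.
Our control function is subanalytic, and we deduce that such a family is
trivialized by a subanalytic, hence bi-H\"older, homeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $F:(\Cc^n\times\Cc,0)\longrightarrow(\Cc,0)$ be a holomorphic germ,
$n\ge2$, and let $f_t(z)=F(z,t)$. We suppose that, for small $t$, $f_t(0)=0$
and the origin is an isolated critical point of $f_t$, with Milnor number
$\mu(t)$. We set
$$X=F^{-1}(0),\quad X_t=f_t^{-1}(0),\quad T=\{0\}\times\Cc,\quad
X^*=X\setminus T.$$

\subsection{Constant Milnor number}

If $\mu(t)$ is constant then the family is topologically trivial. For
$n\ne3$ this is due to L\^e--Ramanujam \cite{LR}, Timourian \cite{Ti} and
King \cite{Ki}; the case $n=3$ is the main theorem of the recent preprint
\cite{OA}. Teissier \cite{T1} had conjectured that a differential condition
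lies behind this triviality, namely Whitney regularity of $X^*$ along $T$.
Brian\c con and Speder \cite{BS} gave a counterexample.

\subsection{Control functions}

Bekka \cite{Be} introduced a weaker differential condition which still
implies topological triviality. Let $U$ be a neighborhood of the origin and
let $M$ be a submanifold of $U\setminus T$. A $C^1$ function
$\rho:U\longrightarrow[0,+\infty)$ with $\rho^{-1}(0)=T\cap U$ is a
\emph{control function} for $M$ if $\rho|_M$ is a submersion and if every
limit of spaces $\ker d_{p}(\rho|_M)$, as $p\in M$ tends to a point of $T$,
contains $\{0\}\times\Cc$. The family is \emph{$(C)$-regular} if, in some
$U$, the set $X^*$ is smooth and one function is a control function for both
$X^*$ and $U\setminus X$. (Along the stratum $X^*$ Bekka's condition is
automatic.)

Whether constant topological type implies $(C)$-regularity is stated as an
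open question by Pl\'enat and Trotman \cite[\S1]{PT}. We answer it, and so
show that Teissier's conjecture becomes true once Whitney's condition is
replaced by Bekka's.

\subsection{Statement of the results}

We fix an integer $k\ge2$.

\begin{theorem}\label{th:A}
The following conditions are equivalent near $t=0$:
\begin{enumerate}
\item $\mu(t)$ is constant;
\item the topological type of $(\Cc^n,X_t,0)$ is constant;
\item the family is $(C)$-regular.
\end{enumerate}
When they hold, the control function $\rho$ can be chosen subanalytic and of
class $C^k$. Moreover for each $e\in\Cc$ there is a continuous subanalytic
vector field $\xi_e=(v_e,e)$, of class $C^{k-1}$ outside $T$, such that
$$v_e|_T=0,\qquad dF(\xi_e)=0,\qquad d\rho(\xi_e)=0.$$
\end{theorem}

\begin{remark}
The closest earlier result is that of Abderrahmane \cite{Ab}, who proved
$(1)\Rightarrow(3)$ for Newton non-degenerate families; see \cite{ET} for
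certain families of line singularities. Parusi\'nski \cite{Pa} trivialized
the $\mu$-constant families $f+tg$ by means of a vector field.
\end{remark}

\begin{remark}
The gradient of $F$ always provides a continuous lift of $\partial_t$
\cite{LS}, but its trajectories might run into $T$. Those of $\xi_e$ cannot,
since they preserve $\rho$. Also all small levels of $\rho$ are transversal
to all the $X_t$: measured with $\rho$, the Milnor radius is uniform. For a
Hermitian norm this can fail, because of the vanishing folds studied by
O'Shea \cite{OS}; see Example \ref{ex:BS}.
\end{remark}

The control function allows us to make the L\^e--Ramanujam--Timourian
trivialization subanalytic.

\begin{theorem}\label{th:B}
If $\mu(t)$ is constant then there is a germ of subanalytic homeomorphism
$\Phi(z,t)=(\Phi_t(z),t)$ of $(\Cc^n\times\Cc,0)$ such that
$$\Phi_0=\id,\qquad\Phi_t(0)=0,\qquad f_t\circ\Phi_t=f_0.$$
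In particular $\Phi$ and $\Phi^{-1}$ are H\"older continuous.
\end{theorem}

\begin{remark}
We use \cite{OA} only for the implication $(1)\Rightarrow(2)$ when $n=3$.
Under hypothesis $(2)$ both theorems are independent of it, for every $n$.
\end{remark}

The main step is not specific to hypersurfaces.

\begin{theorem}\label{th:C}
Let $X\subset\Cc^n\times\Cc$ be a complex analytic germ of pure dimension
$d+1$, $d\ge3$, which contains $T$. Suppose that $X^*=X\setminus T$ is smooth
and satisfies Whitney's condition $(a)$ along $T$. Suppose also that for
$0<\epsilon'\ll|t|\ll\epsilon\ll1$ the cobordism
$$W_t=X_t\cap\{\epsilon'\le\|z\|\le\epsilon\}$$
is diffeomorphic to $L\times[0,1]$, with $L$ simply connected. Then $X^*$ has
a subanalytic control function of class $C^k$.
\end{theorem}

Here is the idea of the proof. The function $\|z\|$ has to be modified only
in a wedge $|t|^\beta<\|z\|<|t|^\alpha$, where $\alpha>1$. Over one circle
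$|t|=r$, Cerf's theorem provides a replacement without critical points. We
carry it down to $t=0$ in a resolution of $X$. This distorts lengths by a
factor $|t|^{-1/q}$, where $q$ is as large as we wish, and the inequality
$\alpha>1$ absorbs the loss.

\begin{remark}
We only treat families with one complex parameter. The function $\rho$ is not
claimed to be analytic or plurisubharmonic, so we say nothing about the
symplectic triviality of $W_t$, discussed in \cite{FP}.
\end{remark}

\bigskip

We work in a box $U=\{\|z\|\le\epsilon,\ |t|\le\delta\}$, with
$\epsilon,\delta<1$, near which all the data are defined; we shrink it
freely. Subanalytic means globally subanalytic. We use curve selection,
\L ojasiewicz's inequality, and subanalytic $C^k$ partitions of unity, see
\cite{DM}. If $R\ge0$ is continuous and subanalytic on $U$, vanishes exactly
on $T$ and is $C^k$ outside $T$, then its derivatives of order at most $k$
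are bounded by a constant times a negative power of $R$. Hence \emph{a large
power of $R$ is $C^k$ on $U$}. We fix a non-decreasing semialgebraic $C^k$
function $\chi:\Rr\longrightarrow[0,1]$, equal to $0$ on $(-\infty,2]$ and to
$1$ on $[3,+\infty)$. In inequalities, $c$ and $C$ are positive constants.

\section{The wedge}\label{sec:wedge}

In this section $X\supset T$ is a complex analytic set of pure dimension
$d+1\ge2$, such that $X^*$ is smooth and $(a)$-regular along $T$. After
shrinking $U$, the function $t$ is a submersion on $X^*$. For $p\in X^*$ and
$e\in\Cc$ let $h_p(e)$ be the shortest vector of the form $(v,e)$ in $T_pX$.
We have $\|v\|=\kappa(p)|e|$, and condition $(a)$ says that
$\kappa(z,t)\to0$ as $z\to0$.

Let $\rho$ be a real $C^1$ function near $p=(z,t)$ on $X^*$. If $z$ is not a
critical point of $\rho|_{X_t}$, we define the \emph{speed} of $\rho$ at $p$
by
$$\spd(\rho,p)=\max_{|e|=1}\ \min\big\{\|v\|\ \big|\ (v,e)\in T_pX,\
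d_p\rho(v,e)=0\big\}.$$
Otherwise we set $\spd(\rho,p)=+\infty$. A \emph{slow radius} is a continuous
subanalytic function $\rho:X\longrightarrow[0,+\infty)$ which vanishes
exactly on $T$, is $C^k$ on $X^*$, and whose speed is finite and tends to $0$
as $z\to0$.

\begin{lemma}\label{lem:wedge}
There are rational numbers $1<\alpha<\beta$ such that, if $U$ is small
enough, $\spd(\|z\|,p)\le3\kappa(p)$ at every point $p\in X^*$ outside the
wedge $\{|t|^\beta<\|z\|<|t|^\alpha\}$.
\end{lemma}

\begin{proof}
Let $Pz$ be the orthogonal projection of $z$ onto $T_zX_t$, and consider the
subanalytic set
$$Z=\big\{(z,t)\in X^*\ \big|\ \|Pz\|\le\tfrac12\|z\|\big\}.$$
Outside $Z$ the vector $w=\|z\|\,Pz/\|Pz\|^2$ is tangent to $X_t$, has length
at most $2$, and satisfies $d\|z\|(w)=1$. The lift
$h_p(e)-d\|z\|(h_p(e))\,(w,0)$ then shows that the speed is at most
$3\kappa$. It remains to put $Z$ inside a wedge.

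We first show that $\|z\|=o(|t|)$ on $Z$ at the origin. If not, curve
selection gives an analytic arc $(z(\tau),t(\tau))$ in
$Z\cap\{\|z\|\ge c|t|\}$ which tends to $0$. Write $z(\tau)=a\tau^m+\cdots$
with $a\ne0$. Then $t(\tau)=O(\tau^m)$, so $|\dot t|\le C\|\dot z\|$, and both
$z/\|z\|$ and $\dot z/\|\dot z\|$ tend to $a/\|a\|$. The vector
$$(\dot z,\dot t)-h(\dot t)=\big(\dot z+o(\|\dot z\|),0\big)$$
is tangent to $X_t$. So $\|Pz\|/\|z\|\to1$, a contradiction.

Thus, for small $U$, the function $\|z\|/|t|$ extends continuously to
$\bar Z$ and vanishes where $t$ does. \L ojasiewicz's inequality gives
$\|z\|\le C|t|^{1+\eta}$ on $Z$, with $\eta>0$.

Next, the points of $T$ where Whitney's condition $(b)$ fails lie in a proper
analytic subset \cite{Wh}. So we can suppose that $(b)$ holds at each
$(0,t_0)$ with $t_0\ne0$. As $p$ tends to such a point, $T_pX$ contains a
vector $(z/\|z\|+o(1),o(1))$. Subtracting the lift $h$ of its second
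component, we find again that $\|Pz\|/\|z\|\to1$. Hence
$\bar Z\cap T\subset\{0\}$, and \L ojasiewicz's inequality gives
$\|z\|\ge c|t|^N$ on $Z$. We choose $1<\alpha<1+\eta$ and
$\beta>\max(N,\alpha)$, and shrink $\delta$.
\end{proof}

In particular all the critical points of $\|z\|$ on $X_t\setminus\{0\}$ lie
in the wedge. So $W_t$ is diffeomorphic to $X_t\cap\{r_1\le\|z\|\le r_2\}$
whenever $0<r_1\le|t|^\beta$ and $|t|^\alpha\le r_2\le\epsilon$.

\section{Cobordisms}

Suppose that $\mu(t)$ is constant. By conservation of the Milnor number,
$\partial_zF$ does not vanish on $U\setminus T$. By the theorem of
L\^e--Saito and Teissier \cite{LS,T1},
\begin{equation}\label{eq:LS}
\frac{|\partial_tF|}{\|\partial_zF\|}\longrightarrow0
\quad\text{on }U\setminus T,\text{ as }z\to0.
\end{equation}
On $X^*$ this quotient is $\kappa$. So Section \ref{sec:wedge} applies to
$X=F^{-1}(0)$, with $d=n-1$. The next lemma comes from \cite{LR}; we recall
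the argument.

\begin{lemma}\label{lem:LR}
If $\mu(t)=\mu$ is constant and $n\ge4$, then $W_t$ is diffeomorphic to
$L\times[0,1]$ with $L$ simply connected.
\end{lemma}

\begin{proof}
For very small $s\ne0$, let $G$ and $G'$ be the intersections of
$f_t^{-1}(s)$ with the balls of radii $\epsilon$ and $\epsilon'$. By
Ehresmann's theorem $W_t$ is diffeomorphic to $W=\overline{G\setminus G'}$,
and $G$ is diffeomorphic to the Milnor fiber of $f_0$, while $G'$ is the
Milnor fiber of $f_t$. By \cite{M1} both have the homotopy type of a wedge of
$\mu$ spheres of dimension $d$, and both have simply connected boundary.

A small perturbation of $\|z\|^2$ is a Morse function on $W$ with indices at
most $d$. So $H_d(G,G')$ is free, the other groups $H_i(G,G')$ vanish, and
there is an exact sequence
$$0\longrightarrow\Zz^\mu\longrightarrow\Zz^\mu\longrightarrow H_d(G,G')
\longrightarrow0.$$
Therefore $H_*(W,\partial G')=H_*(G,G')=0$. Moreover $W$ is obtained from
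$\partial G$ by attaching handles of index at least $d\ge3$, so it is simply
connected. As $\dim W\ge6$, the $h$-cobordism theorem \cite{M2} applies.
\end{proof}

Since $t$ is complex, we need product structures over a whole circle of
parameters. They are provided by the pseudo-isotopy theorem \cite{Ce}.

\begin{theorem*}[Cerf]
Let $L$ be a closed simply connected manifold of dimension at least $5$. The
space of smooth functions $L\times[0,1]\longrightarrow[0,1]$ without critical
points, equal to $0$ on $L\times\{0\}$ and to $1$ on $L\times\{1\}$, is path
connected.
\end{theorem*}

\begin{lemma}\label{lem:circle}
Let $L$ be as in Cerf's theorem, and let $M\longrightarrow S^1$ be a smooth
bundle with fiber $L\times[0,1]$, whose boundary has two components
$\partial_\pm M$. Let $\sigma_\pm$ be smooth functions near $\partial_\pm M$.
Suppose that $\sigma_-=1$ on $\partial_-M$, with positive inward derivative,
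and that $\sigma_+=4$ on $\partial_+M$, with negative inward derivative. Then
there is a smooth function $M\longrightarrow[1,4]$, equal to $\sigma_\pm$
near $\partial_\pm M$, which has no critical point on any fiber.
\end{lemma}

\begin{proof}
The manifold $M$ is the mapping torus of a diffeomorphism $g$ of
$L\times[0,1]$ which preserves each end. Let $\tau_0$ be the projection onto
$[0,1]$. Join $\tau_0$ to $\tau_0\circ g$ by a smooth path in Cerf's space,
stationary near its ends. This defines $\tau:M\longrightarrow[0,1]$, without
critical points on the fibers, and we can suppose that
$\partial_-M=\tau^{-1}(0)$. A vector field tangent to the fibers, on which
$d\tau=1$, identifies $M$ with $\partial_-M\times[0,1]$.

Choose a smooth function $a>0$ on $M$, equal to
$\partial\sigma_\pm/\partial\tau$ near $\partial_\pm M$, with integral less
than $3$ on each segment $\{x\}\times[0,1]$. By adding a multiple, depending
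on $x$, of a bump function of $\tau$, we make all these integrals equal to
$3$. The required function is $1+\int_0^\tau a$.
\end{proof}

\section{Inside the wedge}\label{sec:inside}

In this section $X$ satisfies the hypotheses of Theorem \ref{th:C}, and
$\alpha,\beta$ are given by Lemma \ref{lem:wedge}.

Let $I=(z_1,\ldots,z_n)$, and let $N>0$ be an integer such that $N\alpha$ and
$N\beta$ are integers. By Hironaka's theorem (see \cite{BM}) there is a
proper map from a complex manifold $Y$ onto $X$, which is an isomorphism over
$X^*\cap\{t\ne0\}$, and which transforms the product of the four ideals
$$I,\qquad(t),\qquad I^N+(t^{N\alpha}),\qquad I^N+(t^{N\beta})$$
into the ideal of a normal crossing divisor. Each factor is then locally
generated by a monomial. We regard $z$ and $t$ as functions on $Y$, and set
$E=\{t=0\}\subset Y$. Each point of $E$ is the center of a chart
$(y_1,\ldots,y_{d+1})$, $|y_j|<1$, in which
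$$t=y^m=y_1^{m_1}\cdots y_l^{m_l}\quad(m_1,\ldots,m_l\ge1),\qquad
z=y^a\,g(y),$$
where $g$ is holomorphic with values in $\Cc^n\setminus\{0\}$.

Since the ideal $(y^{Na},y^{N\alpha m})$ is principal, the entries of
$a-\alpha m$ are all non-negative or all non-positive. The same holds for
$a-\beta m$. Hence
$$\varphi=\|z\|/|t|^\alpha\qquad\text{and}\qquad\psi=\|z\|/|t|^\beta$$
extend to continuous maps $Y\longrightarrow[0,+\infty]$, each of which is
real analytic where it is finite and non-zero. We stratify $E$ by the number
$l$ of branches. By Sard's theorem we can choose $c_+\ge1$ and $0<c_-\le1$
which are regular values of $\varphi$ and $\psi$ respectively on every
stratum. For small $r>0$ the set
$$K=\big\{\varphi\le c_+,\ \psi\ge c_-,\ |t|\le r\big\}\subset Y$$
is compact. Its \emph{outer face} $\{\varphi=c_+\}$ and its \emph{inner face}
$\{\psi=c_-\}$ are disjoint. We identify $K\setminus E$ with
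$$K^*=\big\{(z,t)\in X\ \big|\ c_-|t|^\beta\le\|z\|\le c_+|t|^\alpha,\
0<|t|\le r\big\}.$$
In a chart centered at a point of $K\cap E$ we have $a\le\beta m$, because
$\psi\ne0$ at the center. In particular $a_j=0$ for $j>l$.

We now fix an integer $q>1/(\alpha-1)$, and in each chart we substitute
$$y_j=s_j^{\,q}\exp(i\theta_j),\qquad s_j\ge0,\quad j=1,\ldots,l.$$
Two equations of the same branch differ by a unit $u$, which multiplies $s_j$
by $|u|^{1/q}$ and adds $\arg u$ to $\theta_j$. So these charts and
$Y\setminus E$ glue to a real analytic manifold with corners $\hat Y$, proper
over $Y$. It is the real oriented blow-up used by A'Campo \cite{AC}, with the
radii replaced by their $q$-th roots. Let $\hat K\subset\hat Y$ be the
preimage of $K$; it is a compactification of $K^*$. The map $\theta=\arg t$
extends smoothly to $\hat Y$. In the charts we have
\begin{equation}\label{eq:omega}
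\theta=\sum_{j\le l}m_j\theta_j,\qquad
\omega:=d\log|t|=q\sum_{j\le l}m_j\frac{ds_j}{s_j}.
\end{equation}

We fix a Riemannian metric $|\cdot|$ on $\hat Y$. In a chart centered on
$K\cap E$,
$$dz=y^a\Big(dg+g\sum_{j\le l}a_j\Big(q\frac{ds_j}{s_j}+i\,d\theta_j\Big)\Big)
\qquad\text{and}\qquad s_j\ge|t|^{1/q}.$$
As $\hat K$ is compact and $\|z\|\le c_+|t|^\alpha$, every tangent vector
$\zeta$ at a point of $K^*$ satisfies
\begin{equation}\label{eq:dz}
\|dz(\zeta)\|\le C\,|t|^{\alpha-1/q}\,|\zeta|.
\end{equation}

\begin{lemma}\label{lem:field}
For small $r$ there is a smooth vector field $\xi$ near $\hat K$ such that:
\begin{itemize}
\item $ds_j(\xi)>0$ on $\{s_j=0\}$, in every chart;
\item $d\theta(\xi)=0$;
\item $d\varphi(\xi)=0$ near the outer face, and $d\psi(\xi)=0$ near the
inner face;
\item $\omega(\xi)\ge c\,(1+|\omega|)$ on $K^*$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p\in\hat K\cap\{t=0\}$, and take a chart centered at its image in $Y$.
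The forms $ds_1,\ldots,ds_l,d\theta$ are independent at $p$. If $p$ lies on
the outer face, they remain independent when we add $d\varphi$. Indeed on
$\{s_1=\cdots=s_l=0\}$ the function $\varphi$ depends only on
$y_{l+1},\ldots,y_{d+1}$, and $c_+$ is a regular value. The same holds for
$\psi$ on the inner face. So near $p$ there is a field with the first three
properties. These properties are convex and do not depend on the chart, so a
partition of unity gives $\xi$ near $\hat K\cap\{t=0\}$.

Near $p$ we have $ds_j(\xi)\ge c$ for all $j\le l$. By \eqref{eq:omega} it
follows that $\omega(\xi)\ge c\sum1/s_j$, while $1+|\omega|\le C\sum1/s_j$.
Finitely many such neighborhoods cover $\hat K$ when $r$ is small.
\end{proof}

We fix such an $r$, with moreover $4c_-r^\beta<c_+r^\alpha$.

\begin{lemma}\label{lem:sigma}
There is a subanalytic $C^k$ function $\sigma:K^*\longrightarrow[1,4]$, equal
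to $\psi/c_-$ near the inner face and to $4\varphi/c_+$ near the outer face,
and there are vector fields $\zeta_0,\zeta_1,\zeta_2$ on $K^*$, bounded for
the metric of $\hat Y$, which are dual to the forms
$\omega,d\theta,d\sigma$.
\end{lemma}

\begin{proof}
Let $M=K\cap\{|t|=r\}$. By Lemma \ref{lem:wedge} and Ehresmann's theorem,
$\theta:M\longrightarrow S^1$ is a bundle with fiber
$W_t\cong L\times[0,1]$, where $\dim L=2d-1\ge5$. Lemma \ref{lem:circle},
applied to $\sigma_-=\psi/c_-$ and $\sigma_+=4\varphi/c_+$, gives a function
$\sigma_M$ such that $(\theta,\sigma_M)$ is a submersion on $M$.

Consider a forward trajectory of $\xi$ starting in $\hat K$. It leaves
$\{t=0\}$ at once, it does not cross the two faces, and $\log|t|$ increases
along it at rate at least $c$. So it reaches $M$ in finite time, and
transversally. The point of arrival defines a map
$\Pi:\hat K\longrightarrow M$ which is smooth, with surjective differential,
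on the whole of $\hat K$, including $\{t=0\}$. The map $\Pi$ preserves
$\theta$; it preserves $\varphi$ near the outer face and $\psi$ near the
inner face. Hence $\sigma'=\sigma_M\circ\Pi$ has the required form near the
faces, $d\sigma'(\xi)=0$, and $d\theta,d\sigma'$ are independent on $\hat K$.

As $\hat K$ is compact, there are bounded fields $\eta_1,\eta_2$ dual to
$d\theta,d\sigma'$. On $K^*$ the fields
$$\zeta_0'=\frac{\xi}{\omega(\xi)},\qquad
\zeta_j'=\eta_j-\frac{\omega(\eta_j)}{\omega(\xi)}\,\xi\quad(j=1,2)$$
are dual to $\omega,d\theta,d\sigma'$. They are bounded, by the last property
in Lemma~\ref{lem:field}.

It remains to make $\sigma'$ subanalytic. Take a finite subanalytic $C^k$
partition of unity $(\chi_\nu)$ on $\hat K$, with small supports contained in
analytic charts of $\hat Y$. If the support of $\chi_\nu$ meets the inner or
outer face then $\sigma'$ is analytic near it, and we set
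$\sigma_\nu=\sigma'$. Otherwise let $\sigma_\nu$ be a polynomial in the
coordinates which is $C^1$-close to $\sigma'$ on the part of the support
lying in $\hat K$. Then $\sigma=\sum\chi_\nu\sigma_\nu$ equals $\sigma'$ near
the faces and is $C^1$-close to it. It is subanalytic on $K^*\subset X$,
because $\hat Y\longrightarrow X$ is proper and analytic.

Since the $\zeta_j'$ are bounded, the matrix of $\omega,d\theta,d\sigma$ on
these fields is uniformly close to the identity. Inverting it gives the
fields $\zeta_j$. Finally $\zeta_2$ is tangent to the fibers $X_t$, so
$\sigma$ has no critical point on them. Its extrema on each fiber are thus on
the faces, and its values lie in $[1,4]$.
\end{proof}

\begin{lemma}\label{lem:slow}
After shrinking $U$, the set $X$ has a slow radius.
\end{lemma}

\begin{proof}
We take $\delta<r$. We set $\rho=\|z\|$ outside $K^*$, and on $K^*$
$$\rho=\sigma\cdot\Big(\big(1-\chi(\sigma)\big)\,c_-|t|^\beta
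+\chi(\sigma)\,\frac{c_+}{4}|t|^\alpha\Big).$$
Near both faces this formula gives $\|z\|$, so $\rho$ is $C^k$ on $X^*$. It
is subanalytic. On $K^*$ we have $0<\rho\le c_+|t|^\alpha$, and $z\to0$ forces
$t\to0$. So $\rho$ is continuous on $X$ and vanishes exactly on $T$. Outside
$K^*$ its speed is at most $3\kappa$, by Lemma \ref{lem:wedge}.

On $K^*$ the second factor of $\rho$ is a non-decreasing function of
$\sigma$. Hence
$$d\log\rho=A\,d\sigma+B\,\omega,\qquad A\ge\tfrac14,\quad
\alpha\le B\le\beta.$$
In particular $d\rho(\zeta_2)>0$, so the speed is finite. For $|e|=1$ we put
$$\zeta=\operatorname{Re}(e/t)\,\Big(\zeta_0-\frac BA\,\zeta_2\Big)
+\operatorname{Im}(e/t)\,\zeta_1.$$
Then $d\rho(\zeta)=0$, and $dt(\zeta)=e$ because $dt/t=\omega+i\,d\theta$.
Moreover $|\zeta|\le C/|t|$. By \eqref{eq:dz},
$$\spd(\rho,p)\le C\,|t|^{\alpha-1-1/q}\qquad\text{on }K^*.$$
The exponent is positive by the choice of $q$.
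\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}]
Let $\rho$ be a slow radius. The nearest point retraction $\nu$ onto $X^*$ is
analytic and subanalytic on an open subanalytic neighborhood $V$ of $X^*$ in
$U\setminus T$, on which we can suppose that $\|p-\nu(p)\|<\frac12\|z\|$. We
patch $\rho\circ\nu$ on $V$ with $\|z\|$ on $U\setminus X$ by a partition of
unity. A large power of the result is $C^k$ on $U$ and vanishes exactly on
$T$. On $X^*$ it is a submersion with the same speed as $\rho$, so it is a
control function.
\end{proof}

\section{Curves and surfaces}

From now on $X=F^{-1}(0)$. For $n\le3$ we use simultaneous resolution
instead of cobordisms. A \emph{weak simultaneous resolution} is a proper
modification $\pi:Y\longrightarrow X$, flat over the parameter disk, which
resolves every fiber, and such that the reduced space $\pi^{-1}(T)$ is a
locally trivial family over $T$.

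\begin{theorem*}[Teissier \cite{T2}, Laufer \cite{La}]
A weak simultaneous resolution exists for a $\mu$-constant family of reduced
plane curve germs. It also exists for a flat family of normal Gorenstein
surface germs $(X_t,0)$ which are all homeomorphic.
\end{theorem*}

\begin{lemma}\label{lem:all}
If $\mu(t)$ is constant then $X$ has a slow radius, for every $n\ge2$.
\end{lemma}

\begin{proof}
For $n\ge4$ we apply Lemmas \ref{lem:LR} and \ref{lem:slow}. For $n=3$ the
germs $(X_t,0)$ are homeomorphic by \cite{OA}. So for $n=2,3$ there is a weak
simultaneous resolution. When $n=3$ the singular points of the exceptional
curves form sections over $T$, which we blow up repeatedly. In both cases we
obtain a proper map $\pi:Y\longrightarrow X$, an isomorphism over $X^*$, such
that each point of $E'=\pi^{-1}(T)$ is the center of a chart
$(y_1,\ldots,y_d,t)$ in which $E'=\{y_1\cdots y_l=0\}$.

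Let $\rho$ be the norm of the canonical section of $\mathcal O(E')$, for a
subanalytic $C^k$ Hermitian metric. It descends to $X$ and vanishes exactly
on $T$. In a chart $\rho=u\,|y_1\cdots y_l|$, with $u>0$ of class $C^k$. Let
$\partial_e$ be the coordinate lift of $e$, $|e|=1$, and let $\eta$ be the
radial field $|y_1|\,\partial/\partial|y_1|$. Near the center,
$d\log\rho(\partial_e)$ is bounded and $d\log\rho(\eta)\ge\frac12$. So
$d\rho(\partial_e-\lambda\eta)=0$ for a bounded function $\lambda$. As $z$ is
divisible by $y_1\cdots y_l$, both $dz(\partial_e)$ and $dz(\eta)$ vanish on
$E'$. Since $\pi$ is proper, the speed tends to $0$ as $z\to0$.
\end{proof}

\section{The ambient space}

We suppose that $\mu(t)$ is constant. We extend the definitions of $h_p$ and
of the speed to all $p\in U\setminus T$, by using the level of $F$ through
$p$ in place of $X$. By \eqref{eq:LS}, $h_p(e)\to(0,e)$ as $z\to0$.

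\begin{lemma}\label{lem:gamma}
After shrinking $U$, there are an open subanalytic neighborhood $V$ of $X^*$
in $U\setminus T$ and a subanalytic $C^k$ function $\gamma>0$ on $V$ such
that:
\begin{itemize}
\item[(i)] $(F,\gamma,t)$ is a submersion on $V$, and the speed of $\gamma$
tends to $0$ as $z\to0$;
\item[(ii)] $\gamma\to0$ if and only if $z\to0$;
\item[(iii)] $\{p\in V\mid|F|\le4\gamma\}$ is closed in $U\setminus T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho_0$ be a slow radius, defined in a larger box, and let $\nu$ be the
nearest point retraction of an open subanalytic neighborhood of $X^*$. Let
$V$ be the set of points $p=(z,t)\in U$ of this neighborhood where
$$\|p-\nu(p)\|<\tfrac12\|z\|,\qquad
\spd(\rho_0\circ\nu,p)<\spd(\rho_0,\nu(p))+\|z\|.$$
The speed is finite on an open set, and there it is continuous, since it is
computed from the shortest solutions of a linear system of maximal rank. So
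$V$ is open. It contains $X^*$, and $\rho_0\circ\nu$ satisfies (i) and (ii).

On the compact set $U\setminus V$ the function $F$ vanishes only on $T$. By
\L ojasiewicz's inequality $|F|\ge c\|z\|^N$ on $U\setminus V$, and
$\rho_0\circ\nu\le C\|z\|^\eta$ on $V$, with $\eta>0$. Let $\gamma$ be a small
multiple of a large power of $\rho_0\circ\nu$, so that
$5\gamma\le c\|z\|^N$. Then (i) and (ii) persist. A limit point of
$\{|F|\le4\gamma\}$ satisfies $|F|\le\frac45c\|z\|^N$, so it lies in $V$ or in
$T$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
The implication $(3)\Rightarrow(2)$ is Bekka's isotopy theorem \cite{Be}, and
$(2)\Rightarrow(1)$ is the topological invariance of the Milnor number
\cite{T1}. We suppose (1). We set
$$\lambda=\chi\big(|F|/\gamma\big),\qquad
\lambda'=\chi\big(|F|/\gamma-1\big)$$
on $V$, and $\lambda=\lambda'=1$ outside $V$. By (iii) these functions are
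$C^k$ on $U\setminus T$. Let
$$R=(1-\lambda)\,\gamma+\lambda\,|F|.$$
This function is positive and $C^k$ on $U\setminus T$, and it extends
continuously by $0$ on $T$. Near $X^*$ it equals $\gamma$, so it is a
submersion on each $X_t\setminus\{0\}$. On $V$ it is the composition of
$(F,\gamma)$ with a positive function on $\Cc\times(0,+\infty)$ which is
homogeneous of degree one, hence without critical points by Euler's relation.
Near the other points of $U\setminus T$ it equals $|F|\ne0$. So $R$ is a
submersion on $U\setminus T$.

For $p\in V$ let $h'_p(e)$ be the shortest vector $(v,e)$ annihilated by $dF$
and $d\gamma$. We put
$$\xi_e=(1-\lambda')\,h'(e)+\lambda'\,h(e).$$
This field is subanalytic, and $C^{k-1}$ on $U\setminus T$. By (i) and
\eqref{eq:LS} it extends continuously by $(0,e)$ on $T$. Clearly
$dF(\xi_e)=0$. Where $\lambda'=0$ we also have $d\gamma(\xi_e)=0$, and near a
point where $\lambda'\ne0$ we have $R=|F|$. In both cases $dR(\xi_e)=0$.

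Let $\rho$ be a power of $R$ which is $C^k$ on $U$. For $M=X^*$ and for
$M=U\setminus X$, the restriction $\rho|_M$ is a submersion and the kernel of
its differential contains all the $\xi_e$. Since $\xi_e\to(0,e)$ along $T$,
the function $\rho$ is a control function for $M$.
\end{proof}

\section{Subanalytic triviality}

The flows of the fields $\xi_e$ need not be subanalytic. We use instead a
special case of Shiota's version of Thom's first isotopy lemma
\cite[Theorem II.6.1]{Sh}.

\begin{theorem*}[Shiota]
Let $g$ be a proper subanalytic $C^2$ map from a subanalytic $C^2$ manifold
with boundary onto $\Rr^m$. If $g$ is a submersion on the interior and on the
boundary, then $g$ is trivialized by a subanalytic homeomorphism.
\end{theorem*}

Here $\Rr^m$ can be replaced by any product of open intervals and disks. We
trivialize the family near $X$ and away from $X$ separately. Then we
interpolate between the two trivializations by means of the parameter, as in
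\cite[\S4]{Bo}.

\begin{proof}[Proof of Theorem \ref{th:B}]
Let $V,\gamma$ be as in Lemma \ref{lem:gamma}. The sets
$$A=\{p\in V\mid|F|\le\gamma\},\qquad
B=(U\setminus T)\setminus\{p\in V\mid|F|<\gamma\}$$
are closed in $U\setminus T$ and cover it. Let $S$ be equal to $\gamma$ on
$A$, to $|F|$ on $B$, and to $0$ on $T$. It is continuous and vanishes only
on $T$. Choose $r_0>0$ such that $S>2r_0$ where $\|z\|=\epsilon$. Let
$D=\{|t|<\delta\}$ and $\Omega=\{S<r_0,\ t\in D\}$.

By Lemma \ref{lem:gamma} the map $(F/\gamma,\gamma,t)$ is a proper submersion
over $\{|u|<2\}\times(0,r_0)\times D$. So there are a compact manifold $L$
and homeomorphisms
$$a_{u,r,t}:L\longrightarrow\{z\mid(z,t)\in V,\ f_t(z)=ru,\ \gamma(z,t)=r\}.$$
Likewise $(F,t)$ is proper on $B$ over $\{0<|s|<r_0\}\times D$, and it is a
submersion on the interior and on the boundary $\{|F|=\gamma\}$. We pull it
back by $s=r\exp(i\vartheta)$, $-1<\vartheta<7$. We get a compact manifold
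with boundary $G$ and homeomorphisms
$$b_{\vartheta,r,t}:G\longrightarrow
\{z\mid(z,t)\in B,\ f_t(z)=r\exp(i\vartheta)\}.$$
Both families, and their inverses, are jointly continuous and subanalytic.

Let $g_{r,t}=b_{2\pi,r,t}^{-1}\circ b_{0,r,t}$. For $0\le\vartheta\le2\pi$ we
define $\Phi_t$ on the image of $b_{\vartheta,r,0}$ by
$$\Phi_t=b_{\vartheta,r,t}\circ g_{r,\vartheta t/2\pi}\circ g_{r,0}^{-1}
\circ b_{\vartheta,r,0}^{-1}.$$
The values $\vartheta=0$ and $\vartheta=2\pi$ both give
$b_{0,r,t}\circ b_{0,r,0}^{-1}$. So this trivializes $B\cap\Omega$, with
$\Phi_0=\id$ and $f_t\circ\Phi_t=f_0$.

These homeomorphisms preserve the boundaries of the fibers. So for $|u|=1$ we
can set
$$\ell_{u,r,t}=a_{u,r,t}^{-1}\circ\Phi_t\circ a_{u,r,0}:L\longrightarrow L,$$
and we have $\ell_{u,r,0}=\id$. For $|u|\le1$ we define $\Phi_t$ on the image
of $a_{u,r,0}$ by
$$\Phi_t=a_{u,r,t}\circ\ell_{u/|u|,\,r,\,|u|t}\circ a_{u,r,0}^{-1},$$
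where the middle factor is the identity for $u=0$. This is continuous at
$u=0$, because $L$ and the unit circle are compact. It agrees with the former
definition for $|u|=1$, and again $\Phi_0=\id$ and $f_t\circ\Phi_t=f_0$.

Finally we set $\Phi_t(0)=0$. We have $S(\Phi_t(z),t)=S(z,0)$, so $\Phi$ is
continuous along $T$. Thus $\Phi$ is a continuous subanalytic bijection from
$\{z\mid S(z,0)<r_0\}\times D$ onto $\Omega$. It commutes with the proper
maps of these two spaces to $[0,r_0)\times D$, hence it is a homeomorphism.
Continuous subanalytic maps are H\"older on compact sets, by \L ojasiewicz's
inequality.
\end{proof}

\section{Examples}

\begin{example}\label{ex:BS}
The modification of the norm inside the wedge cannot be avoided. The family
$$f_t=x^5+txy^6+y^7w+w^{15}$$
of \cite{BS} has $\mu(t)=364$ for small $t$. Consider the Hermitian form
$Q=|x|^2+|y|^2+|w+3y|^2$ and the Euler field
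$\mathcal E=3x\partial_x+2y\partial_y+w\partial_w$. We look for real
solutions of
$$f_t=0,\qquad\mathcal EQ=0,\qquad(w+3y)\,\partial_xf_t=x\,\partial_wf_t$$
of the form $(x,y,w,t)=(a\tau^8,\tau^5,b\tau^5,c\tau^2)$. After division by
powers of $\tau$, the equations at $\tau=0$ are
$$a^5+ac+b=0,\qquad b^2+9b+20=0,\qquad(b+3)(5a^4+c)=0.$$
The solution $(a,b,c)=(-1,-4,-5)$ has Jacobian determinant $20$, so it
extends to small $\tau$. At the resulting points, for a suitable $\lambda$,
the form $df_t-\lambda\,dQ$ has no term in $dx$ or $dw$, and it vanishes on
$\mathcal E$. As $y\ne0$, it is zero. So $Q$ has critical points on $X_t$ at
a distance of order $|t|^{5/2}$ from the origin, and it is not a control
function.
\end{example}

\begin{example}
Condition $(a)$ alone does not imply $(C)$-regularity. Let
$F=z_1^2+\cdots+z_{n-1}^2-z_n^2(z_n+t^2)$. On $X^*$ we have
$$\|\partial_zF\|\ge|z_n|\max\big(2|z_n+t^2|^{1/2},\,|3z_n+2t^2|\big)
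\ge c\,|z_n|\big(|z_n|+|t|^2\big).$$
Hence $\kappa=O(|z_n|^{1/2})$ and Lemma \ref{lem:wedge} applies. But
$\mu(0)=2$ and $\mu(t)=1$ for $t\ne0$, so the family is not $(C)$-regular.
The wedge contains the critical point $(0,\ldots,0,-t^2)$ of $\|z\|$.
\end{example}

\begin{thebibliography}{MM}

\bibitem[Ab]{Ab} O.~M.~Abderrahmane, \emph{On deformation with constant
Milnor number and Newton polyhedron}, Math. Z. 284 (2016), 167--174.

\bibitem[AC]{AC} N.~A'Campo, \emph{La fonction z\^eta d'une monodromie},
Comment. Math. Helv. 50 (1975), 233--248.

\bibitem[Be]{Be} K.~Bekka, \emph{C-r\'egularit\'e et trivialit\'e
topologique}, Singularity theory and its applications (Warwick 1989), Lecture
Notes in Math. 1462, Springer, 1991, 42--62.

\bibitem[BM]{BM} E.~Bierstone and P.~Milman, \emph{Canonical
desingularization in characteristic zero by blowing up the maximum strata of
a local invariant}, Invent. Math. 128 (1997), 207--302.

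\bibitem[Bo]{Bo} A.~Bodin, \emph{Invariance of Milnor numbers and topology of
complex polynomials}, Comment. Math. Helv. 78 (2003), 134--152.

\bibitem[BS]{BS} J.~Brian\c con and J.-P.~Speder, \emph{La trivialit\'e
topologique n'implique pas les conditions de Whitney}, C. R. Acad. Sci. Paris
280 (1975), 365--367.

\bibitem[Ce]{Ce} J.~Cerf, \emph{La stratification naturelle des espaces de
fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la
pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[DM]{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories
and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem[ET]{ET} C.~Eyral and \"O.~Turhan, \emph{Bekka's $(c)$-regularity
condition and families of line singularities with constant L\^e numbers},
arXiv:2508.14545.

\bibitem[FP]{FP} J.~Fern\'andez de Bobadilla and T.~Pe\l ka, \emph{Symplectic
monodromy at radius zero and equimultiplicity of $\mu$-constant families},
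Ann. of Math. 200 (2024), 153--299.

\bibitem[Ki]{Ki} H.~King, \emph{Topological type in families of germs},
Invent. Math. 62 (1980), 1--13.

\bibitem[La]{La} H.~Laufer, \emph{Weak simultaneous resolution for
deformations of Gorenstein surface singularities}, Proc. Sympos. Pure Math.
40, Part 2, Amer. Math. Soc., 1983, 1--29.

\bibitem[LR]{LR} L\^e D.~T. and C.~P.~Ramanujam, \emph{The invariance of
Milnor's number implies the invariance of the topological type}, Amer. J.
Math. 98 (1976), 67--78.

\bibitem[LS]{LS} L\^e D.~T. and K.~Saito, \emph{La constance du nombre de
Milnor donne des bonnes stratifications}, C. R. Acad. Sci. Paris 277 (1973),
793--795.

\bibitem[M1]{M1} J.~Milnor, \emph{Singular points of complex hypersurfaces},
Ann. of Math. Studies 61, Princeton University Press, 1968.

\bibitem[M2]{M2} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem},
Princeton University Press, 1965.

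\bibitem[OA]{OA} OpenAI, \emph{Topological triviality of $\mu$-constant
families of surface singularities}, preprint, September 2026,
\texttt{github.com/openai/math}.

\bibitem[OS]{OS} D.~O'Shea, \emph{Vanishing folds in families of
singularities}, Proc. Sympos. Pure Math. 40, Part 2, Amer. Math. Soc., 1983,
293--303.

\bibitem[Pa]{Pa} A.~Parusi\'nski, \emph{Topological triviality of
$\mu$-constant deformations of type $f(x)+tg(x)$}, Bull. London Math. Soc. 31
(1999), 686--692.

\bibitem[PT]{PT} C.~Pl\'enat and D.~Trotman, \emph{On the multiplicities of
families of complex hypersurface-germs with constant Milnor number},
Internat. J. Math. 24 (2013); arXiv:1202.5177.

\bibitem[Sh]{Sh} M.~Shiota, \emph{Geometry of subanalytic and semialgebraic
sets}, Progress in Math. 150, Birkh\"auser, 1997.

\bibitem[T1]{T1} B.~Teissier, \emph{Cycles \'evanescents, sections planes et
conditions de Whitney}, Ast\'erisque 7--8 (1973), 285--362.

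\bibitem[T2]{T2} B.~Teissier, \emph{R\'esolution simultan\'ee I, II},
S\'eminaire sur les singularit\'es des surfaces, Lecture Notes in Math. 777,
Springer, 1980, 71--146.

\bibitem[Ti]{Ti} J.~G.~Timourian, \emph{The invariance of Milnor's number
implies topological triviality}, Amer. J. Math. 99 (1977), 437--446.

\bibitem[Wh]{Wh} H.~Whitney, \emph{Tangents to an analytic variety}, Ann. of
Math. 81 (1965), 496--549.

\end{thebibliography}

\end{document}
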